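\documentclass{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,bm,enumitem}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\x}{\bm{x}}
\newcommand{\w}{\bm{w}}
\newcommand{\U}{\bm{U}}
\newcommand{\V}{\bm{V}}
\newcommand{\bb}{\bm{\beta}}
\newcommand{\hb}{\hat{\bm{\beta}}}
\newcommand{\bt}{\bm{\theta}}
\newcommand{\G}{\bm{\Gamma}}
\begin{document}

\title{Exact Dimension Thresholds for the Bootstrap in Logistic Regression and other M-Estimation Methods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In a regression with $p$ parameters and $n$ observations, the bias of an M-estimator can spoil the normal approximation once $p$ is of order $n^{1/2}$. We determine how much further the bootstrap can go. For smooth convex losses and sub-Gaussian covariates, with or without a correct model, Efron's bootstrap and the perturbation bootstrap are consistent for linear contrasts when $p=o(n^{3/4})$. The same range holds for the residual bootstrap in robust regression, where the exponent obtained by Mammen (1989) is $2/3$. With $k$ nested levels of resampling the range becomes $p=o(n^{(2k+1)/(2k+2)})$. This condition is sharp for every $k$, and the threshold $n^{3/4}$ is already attained in correctly specified logistic regression with Gaussian covariates. The argument builds on an idea of Das, Chatterjee and Lahiri (2019) for the Lasso: a diverging bias does no harm if it is a non-random translation which the bootstrap repeats.
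\end{abstract}
\tableofcontents

\section{Introduction}
Let $(\x_1,y_1),\dots,(\x_n,y_n)$ be independent and identically distributed (iid) copies of $(\x,y)$, where $y$ is a response and $\x\in\mathbb R^p$ is a vector of covariates. The dimension $p$ and the law of $(\x,y)$ may change with $n$. For a loss $\ell(y,t)$ which is convex in $t$, the regression M-estimator is
\begin{equation}\label{eq:def}
\hb_n=\operatorname*{arg\,min}_{\bm t}\sum_{i=1}^n\ell(y_i,\x_i^\top\bm t).
\end{equation}
Its target is the solution $\bb$ of $\E[\ell'(y,\x^\top\bb)\x]=\bm 0$, where primes denote derivatives in $t$. Least squares, robust regression, and logistic and Poisson regression are of this form, whether or not the working model is true. We are interested in $\bm T_n=\sqrt n\bm D_n(\hb_n-\bb)$, where $\bm D_n$ is a non-random $q\times p$ matrix and $q$ is fixed.

The bias of $\bm T_n$ is in general of order $p/\sqrt n$ [cf. Huber (1973)]. So the usual normal approximation is limited to $p=o(n^{1/2})$, a range which He and Shao (2000) reached up to a logarithm for smooth losses. The standard alternative is Efron's bootstrap, which resamples the pairs $(\x_i,y_i)$. It breaks down when $p$ is proportional to $n$ [cf. El Karoui and Purdom (2018)]. The question is where, between $n^{1/2}$ and $n$, the breakdown happens. For least squares, Mammen (1993) proved consistency when $p=o(n^{3/4})$, using the closed form of the estimator. For other losses, including the logistic one, we know of no result on Efron's bootstrap that covers a diverging bias.

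Our starting point is the treatment of the Lasso by Das, Chatterjee and Lahiri (2019). When the Lasso selects the right signs, its error is a linear statistic plus a non-random shift. The shift diverges, so the normal approximation fails. The bootstrap has the same shift, and this cancels because a translate of a convex set is convex. Their shift depends only on a vector of signs and is reproduced exactly. The shift of (\ref{eq:def}) is caused by the dimension. It has no closed form, and resampling reproduces it only approximately.

We measure the discrepancy by treating the sample and all its resamples as weighted versions of one data set. Theorem \ref{th:exp} shows that a weighted M-estimator is a linear statistic plus a shift which is a polynomial in $p/n$ and in the moments of the weights. The coefficients are bounded and do not depend on the weights. Hence the shifts can be compared without being evaluated. This places the methods of inference in three classes:
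\begin{enumerate}[label=(\Roman*),leftmargin=*]
\item The normal approximation removes no term of the shift, and is valid for $p=o(n^{1/2})$.
\item A single bootstrap removes the first term, and is valid for $p=o(n^{3/4})$. This applies to Efron's, the perturbation and the residual bootstrap; cf. Theorems \ref{th:boot} and \ref{th:res}.
\item Efron's bootstrap with $k$ nested levels removes $k$ terms, and is valid for $p=o(n^{(2k+1)/(2k+2)})$; cf. Theorem \ref{th:iter}. For the double bootstrap this is $p=o(n^{5/6})$.
\end{enumerate}
No logarithmic factor is lost. Theorem \ref{th:sharp} gives a single model in which the condition in (III) is necessary for every $k$. It also shows that no choice of perturbation weights improves on $n^{3/4}$, and that $n^{3/4}$ is the exact threshold of Efron's bootstrap in a correctly specified logistic regression.

Some further work should be compared with these results. Bickel and Freedman (1983) proved that the residual bootstrap works for least squares contrasts when $p/n\to0$, a setting with no bias. Mammen (1989) showed that in robust regression it can capture a diverging bias. His condition is $p^{3/2}\log n=o(n)$ when all leverages are of order $p/n$. He allows arbitrary fixed designs, while our larger range is for random designs. Chatterjee and Bose (2005) studied weighted bootstraps for estimating equations of slowly growing dimension. Bias corrections valid up to about $n^{2/3}$ were obtained by Chang et al. (2023) for least squares, and by Lin et al. (2024) for the jackknife in a general class of Z-estimators. The exponent $3/4$ appears for the parametric bootstrap in stratified models, whose nuisance parameters separate [cf. Bellio et al. (2023)]. Koltchinskii (2022) reduced the bias of smooth functionals in high-dimensional parametric models by taking finite differences along a bootstrap chain, and we use the same algebra for Efron's chain. When $p$ is proportional to $n$, limit theory is available from El Karoui et al. (2013), Lei et al. (2018), Sur and Cand\`es (2019) and, with resampling weights, Clart\'e et al. (2024). Our leave-one-out arguments, and the equations used in the examples, come from that line of work.

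Section \ref{sec:desc} defines the bootstrap methods and Section \ref{sec:ass} lists the assumptions. The expansion of the weighted estimator is in Section \ref{sec:norm}. Section \ref{sec:main} contains the main results, and Section \ref{sec:proofs} the proofs.

\section{Description of the Bootstrap Methods}\label{sec:desc}
For weights $\w=(w_1,\dots,w_n)\in[0,\infty)^n$, put
\[
\hb(\w)=\operatorname*{arg\,min}_{\bm t}\sum_{i=1}^nw_i\,\ell(y_i,\x_i^\top\bm t).
\]
If a minimizer fails to exist or to be unique, any measurable convention may be used.

\subsection{Efron's Bootstrap and Perturbation Bootstrap}
Both methods use $\bm T_n^*=\sqrt n\bm D_n(\hb(\w)-\hb_n)$ with $\w$ independent of the data. In Efron's bootstrap, $\w$ is multinomial with $n$ trials and equal probabilities. In the perturbation bootstrap, $w_i=G_i/\bar G_n$, where $G_1,\dots,G_n\ge0$ are iid with average $\bar G_n$.

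\subsection{Residual Bootstrap}
This method is for the linear model with $\ell(y,t)=\rho(y-t)$. Let $\hat\epsilon_i=y_i-\x_i^\top\hb_n$, let $\hat t$ minimize $\sum_i\rho(\hat\epsilon_i-t)$, and let $\hat F$ be the empirical law of the $\hat\epsilon_i-\hat t$. Draw $\epsilon_1^*,\dots,\epsilon_n^*$ iid from $\hat F$ and compute $\hb_n^*$ from the pairs $(\x_i,\x_i^\top\hb_n+\epsilon_i^*)$. Then $\bm T_n^*=\sqrt n\bm D_n(\hb_n^*-\hb_n)$.

\subsection{Iterated Bootstrap}
Let $\w^{(1)}=(1,\dots,1)$. Given the past, let $\w^{(j+1)}$ be multinomial with $n$ trials and probabilities $\w^{(j)}/n$. Thus each level is a resample of the previous one. Put $\hb^{(0)}=\bb$, $\hb^{(j)}=\hb(\w^{(j)})$ and
\[
\bm T^{(j)}=\sqrt n\bm D_n\big(\hb^{(j+1)}-\hb^{(j)}\big),\qquad j\ge0 .
\]
So $\bm T^{(0)}=\bm T_n$, and $\bm T^{(1)}$ is Efron's $\bm T_n^*$. Let $\mathcal F_0$ be trivial, and for $j\ge1$ let $\mathcal F_j$ be generated by the data and $\w^{(1)},\dots,\w^{(j)}$.

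For $q=1$ we use iteration by additive corrections [cf. Hall (1986), Hall and Martin (1988)]. Fix $\alpha\in(0,1)$, write $Q_\alpha(\cdot\mid\mathcal F)$ for the conditional $\alpha$-quantile, and set
\begin{equation}\label{eq:iter}
t_{0,j}=0,\qquad t_{k,j}=t_{k-1,j}+Q_\alpha\big(T^{(j+1)}-t_{k-1,j+1}\mid\mathcal F_{j+1}\big).
\end{equation}
The $k$-level critical value is $\hat t_k(\alpha)=t_{k,0}$, a function of the data. The value $\hat t_1(\alpha)$ is the ordinary bootstrap quantile. Each further level estimates the error of the previous one by resampling and corrects it.

\section{Assumptions}\label{sec:ass}
Write $\kappa=p/n$ and
\[
\bm J=\E[\ell''(y,\x^\top\bb)\x\x^\top],\qquad
\bm\xi_i=-\ell'(y_i,\x_i^\top\bb)\bm D_n\bm J^{-1}\x_i,\qquad
\bm\Sigma_n=\Var(\bm\xi_1).
\]
When $q=1$ we write $\sigma_n^2$ for $\bm\Sigma_n$. The Euclidean and operator norms are denoted by $\|\cdot\|$, and $\|X\|_r=(\E\|X\|^r)^{1/r}$. The constants below do not depend on $n$.
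\begin{enumerate}[label=(A.\arabic*),leftmargin=*]
\item $\bm J$ is positive definite, and $\|\bm u^\top\bm J^{-1/2}\x\|_r\le K\sqrt r\,\|\bm u\|$ for all $\bm u\in\mathbb R^p$ and $r\ge1$.
\item $\ell(y,\cdot)$ is convex and infinitely differentiable. For all $j,r\ge1$, the envelope $M_j(\x,y)=\sup_{|t|\le1}|\ell^{(j)}(y,\x^\top\bb+t)|$ satisfies $\|M_j\|_r\le K_{j,r}$.
\item $\|\bm D_n\bm J^{-1/2}\|\le K$, and the eigenvalues of $\bm\Sigma_n$ are at least $1/K$.
\item $p\le n^{1-\delta}$ for some $\delta>0$.
\item (Perturbation bootstrap only.) The law of $G_1$ is fixed, $\E G_1=\Var(G_1)=1$, and $\E e^{cG_1}<\infty$ for some $c>0$.
\item (Residual bootstrap only.) $y=\x^\top\bb+\epsilon$, where $\epsilon$ is independent of $\x$ and has a fixed law $F$. Also $\ell(y,t)=\rho(y-t)$ for a fixed convex $\rho$, the function $\psi=\rho'$ and each of its derivatives are bounded, $\int\psi\,dF=0$ and $\int\psi'dF>0$.
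\end{enumerate}

Condition (A.1) allows an intercept and dependent coordinates. It needs neither symmetry nor concentration of $\|\x\|$. For instance, let $\x$ be sub-Gaussian with $\E\x\x^\top=\bm I_p$, and let $\|\bb\|$ be bounded. Then (A.1) and (A.2) hold for logistic regression, and also for least squares and Poisson regression if each moment of $y$ is bounded. Indeed $\ell''$ is bounded below on compact sets, and $\E[(\bm u^\top\x)^2;|\x^\top\bb|\le t]\ge\|\bm u\|^2/2$ for a large constant $t$. Condition (A.3) fixes the scale of the contrasts. Condition (A.4) is implied by each of the growth conditions in (I)--(III). Exponential $G_i$, which give the Bayesian bootstrap, satisfy (A.5).

\section{Normal Approximation and the Shift}\label{sec:norm}
Call a non-random $\w$ \emph{admissible} if $0\le w_i\le\log^2n$ and $\sum_iw_i=n$. Its moments are $m_r(\w)=n^{-1}\sum_iw_i^r$. The letter $\lambda$ denotes a finite multiset $\{\lambda_1,\dots,\lambda_l\}$ of integers that are at least $2$. For a sequence $m=(m_r)$, put
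\[
|\lambda|=\sum_s(\lambda_s-1),\qquad m_\lambda=\prod_sm_{\lambda_s}.
\]
Thus $|\lambda|=1$ corresponds to $m_2$, and $|\lambda|=2$ to $m_3$ and $m_2^2$.

\begin{theorem}\label{th:exp}
Assume (A.1)--(A.4). There are a fixed finite set $\Lambda$ of nonempty multisets and non-random vectors $\bm b_{\lambda,n}\in\mathbb R^q$, bounded in $n$, such that the function
\begin{equation}\label{eq:shift}
\bm b_n(m)=\sqrt n\sum_{\lambda\in\Lambda}\kappa^{|\lambda|}\,m_\lambda\,\bm b_{\lambda,n}
\end{equation}
has the following property. For every $\varepsilon>0$,
\[
\sup_{\w\text{ admissible}}\Pb\Big(\Big\|\sqrt n\bm D_n(\hb(\w)-\bb)-n^{-1/2}\sum_{i=1}^nw_i\bm\xi_i-\bm b_n(m(\w))\Big\|>\varepsilon\Big)\to0 .
\]
\end{theorem}

For fixed $p$, expansions in the moments of the weights are classical [cf. Barbe and Bertail (1995)]. What matters here is that the term indexed by $\lambda$ has order $\kappa^{|\lambda|}$, with no further dependence on $p$. We prove this without computing the terms. They are the coefficients of a polynomial which does not depend on the sample size, so they can be bounded by evaluating it at a sample size proportional to $p$; see Lemma \ref{lem:mean}.

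Let $\mathcal C_q$ be the class of convex Borel subsets of $\mathbb R^q$, let $\Phi(\cdot\,;\bm\Sigma)$ be the $N(\bm0,\bm\Sigma)$ measure, and let $\Phi$ be the standard normal distribution function. Define
\[
d_n(\bm e)=\sup_{B\in\mathcal C_q}|\Phi(B-\bm e;\bm\Sigma_n)-\Phi(B;\bm\Sigma_n)|=2\Phi\big(\|\bm\Sigma_n^{-1/2}\bm e\|/2\big)-1 .
\]
The second equality holds because the total variation distance is attained at a half-space. With unit weights, Theorem \ref{th:exp} gives (see Lemma \ref{lem:chain})
\begin{equation}\label{eq:normal}
\Delta_n:=\sup_{B\in\mathcal C_q}|\Pb(\bm T_n\in B)-\Phi(B;\bm\Sigma_n)|=d_n(\bm e_{0,n})+o(1),
\end{equation}
where $\bm e_{0,n}=\bm b_n(1,1,\dots)=O(p/\sqrt n)$. So under (A.4) the shift is the only obstacle to the normal approximation, and $\Delta_n\to1$ when it diverges.

\section{Bootstrap and its Dimension Thresholds}\label{sec:main}
We first treat one level of resampling, then several levels, and finally sharpness.

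\subsection{Bootstrap Approximation of $T_n$}
Let $\Pb_*$ denote probability given the data, and put
\[
\Delta_n^*=\sup_{B\in\mathcal C_q}|\Pb_*(\bm T_n^*\in B)-\Pb(\bm T_n\in B)| .
\]

\begin{theorem}\label{th:boot}
Assume (A.1)--(A.4). For Efron's bootstrap, and under (A.5) for the perturbation bootstrap, there are non-random vectors $\bm e_{1,n}$ such that
\[
\Delta_n^*=d_n(\bm e_{1,n})+o_p(1),\qquad\|\bm e_{1,n}\|=O(p^2/n^{3/2}).
\]
In particular, $\Delta_n^*=o_p(1)$ if $p=o(n^{3/4})$.
\end{theorem}

\begin{theorem}\label{th:res}
Assume (A.1), (A.3), (A.6) and $p=o(n^{3/4})$. Then $\Delta_n^*=o_p(1)$ for the residual bootstrap.
\end{theorem}

Neither the estimator nor the resampling scheme is modified in these theorems. For $n^{1/2}\ll p\ll n^{3/4}$ the bootstrap error tends to $0$, although the error of the normal approximation may tend to $1$.

\subsection{Iterated Bootstrap Confidence Intervals}
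\begin{theorem}\label{th:iter}
Assume (A.1)--(A.4) with $q=1$, and fix $k\ge1$. There are non-random numbers $e_{k,n}=O(p^{k+1}/n^{k+1/2})$ such that, for every $\alpha\in(0,1)$,
\[
\Pb\big(T_n\le\hat t_k(\alpha)\big)=\Phi\big(\Phi^{-1}(\alpha)+(-1)^{k+1}e_{k,n}/\sigma_n\big)+o(1).
\]
In particular, this probability tends to $\alpha$ if $p=o(n^{(2k+1)/(2k+2)})$.
\end{theorem}

The proof shows that $\hat t_k(\alpha)-\sigma_n\Phi^{-1}(\alpha)$ does not depend on $\alpha$, up to $o_p(1)$. Hence, in the stated range, the interval
\[
\big[\bm D_n\hb_n-n^{-1/2}\hat t_k(1-\alpha/2),\ \bm D_n\hb_n-n^{-1/2}\hat t_k(\alpha/2)\big]
\]
has asymptotic coverage $1-\alpha$ and the same asymptotic length as the Wald interval.

\subsection{Sharpness of the Thresholds}
In both examples $\bm D_n=(1,0,\dots,0)$, and $\bm z\sim N(\bm0,\bm I_{p-1})$ is independent of the other variables.
\begin{description}
\item[Least squares, $\mathrm{LS}(\omega)$.] Here $\ell(y,t)=(y-t)^2/2$, $\x=(1,\chi\bm z)$ and $y=\chi-\omega$, where $\chi$ is Bernoulli with mean $\omega\in(0,1)$. The target is $\bb=\bm0$.
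\item[Logistic regression, $\mathrm{LR}(\tau)$.] Here $\ell(y,t)=\log(1+e^{-yt})$, $\x=(v,\bm z)$ with $v\sim N(0,1)$, and $y=\pm1$ with $\Pb(y=1\mid\x)=1/(1+e^{-\tau v})$. The model is correct and $\bb=(\tau,\bm0)$.
\end{description}
Both satisfy (A.1)--(A.3). We call the $k$-level bootstrap \emph{valid} at a given $\alpha$ if $\Pb(T_n\le\hat t_k(\alpha))\to\alpha$.

\begin{theorem}\label{th:sharp}
Let $p=p_n$ satisfy (A.4).
\begin{enumerate}
\item In $\mathrm{LS}(1/e)$, for every $k\ge1$ and $\alpha\in(0,1)$, the $k$-level bootstrap is valid if and only if $p=o(n^{(2k+1)/(2k+2)})$.
\item Let $G_1$ satisfy (A.5). In $\mathrm{LS}(\omega)$ with $2\omega\ne\E G_1^3-4$, the perturbation bootstrap has $\Delta_n^*=o_p(1)$ if and only if $p=o(n^{3/4})$.
\item There is a set $\mathcal N\subset(0,\infty)$, with no accumulation point in $[0,\infty)$, such that the following holds in $\mathrm{LR}(\tau)$ for all $\tau>0$ outside $\mathcal N$. We have $\Delta_n\to0$ if and only if $p=o(n^{1/2})$, and Efron's bootstrap has $\Delta_n^*=o_p(1)$ if and only if $p=o(n^{3/4})$.
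\end{enumerate}
In parts 2 and 3, $\Delta_n^*\to1$ in probability if $p/n^{3/4}\to\infty$.
\end{theorem}

\begin{remark}
The threshold $n^{3/4}$ has a simple algebraic source. The shift of $\bm T_n^*$ is $\bm b_n(m)-\bm b_n(1,1,\dots)$, and it matches that of $\bm T_n$ term by term only if $m_\lambda=2$. The first term requires $m_2=2$, while the second requires $m_2^2=2$. A similar conflict, involving the fourth moment of the weights, arises in the work of Das, Chatterjee and Lahiri (2019) on symmetric intervals.
\end{remark}

\begin{remark}
The results concern intervals obtained by inverting $\bm T_n$. Efron's percentile interval adds the two shifts instead of subtracting them, so it does not benefit from the cancellation. We make no claim about iteration by calibrating the nominal level, about non-smooth losses, or about the sharpness of Theorem \ref{th:res}.
\end{remark}

\section{Proofs}\label{sec:proofs}
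\subsection{Notations}
Replacing $\x$ by $\bm J^{-1/2}\x$ and $\bm D_n$ by $\bm D_n\bm J^{-1/2}$, we assume $\bm J=\bm I_p$ and $\|\bm D_n\|\le K$. Put $Z_i=(\x_i,y_i)$, $\varphi_i(t)=-\ell'(y_i,\x_i^\top\bb+t)$ and $c_{ij}=\varphi_i^{(j)}(0)/j!$. Then
\[
\E c_{i0}\x_i=\bm0,\qquad\E c_{i1}\x_i\x_i^\top=-\bm I_p,\qquad\bm\xi_i=c_{i0}\bm D_n\x_i .
\]
The vector $\hb(\w)-\bb$ is a root of $\bm\Psi(\bt)=n^{-1}\sum_iw_i\varphi_i(\x_i^\top\bt)\x_i$. We write $\bm H(\bt)=-\partial\bm\Psi/\partial\bt$. For $j\ge0$ define
\[
\G_j(\bm u_1,\dots,\bm u_j)=n^{-1}\sum_{i=1}^nw_ic_{ij}\x_i\prod_{s=1}^j\x_i^\top\bm u_s,\qquad\bm R=\bm I_p+\G_1 .
\]
Solving $\bm\Psi=\bm0$ formally leads to $\U_1=\G_0$ and, for $a\ge2$,
\begin{equation}\label{eq:rec}
\U_a=\bm R\U_{a-1}+\sum_{j=2}^a\ \sum_{a_1+\dots+a_j=a}\G_j(\U_{a_1},\dots,\U_{a_j}).
\end{equation}
Put $\bt_A=\U_1+\dots+\U_A$, where $A$ is any fixed integer with $\delta(A+1)\ge6$. For least squares this is the Neumann series used by Mammen (1993).

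If $V$ is a function of the data and the weights and $S\subset\{1,\dots,n\}$, then $V^S$ is its value when $w_i$ is set to $0$ for all $i\in S$. Write $V^i=V^{\{i\}}$, $\nabla_iV=V-V^i$ and $\nabla_S=\prod_{i\in S}\nabla_i$. We have
\begin{equation}\label{eq:leib}
V^S=\sum_{S'\subset S}(-1)^{|S'|}\nabla_{S'}V,\qquad
\nabla_S(VW)=\sum_{S'\subset S}(\nabla_{S'}V)\,(\nabla_{S\setminus S'}W)^{S'}.
\end{equation}

The symbol $\lesssim$ hides constants which depend on those of the assumptions and on fixed quantities such as $r,a,A,|S|$, but not on $n,p,\w$ or on the indices of observations. We write $X\prec t$ if $\|X\|_r\lesssim n^\varepsilon t$ for all $r\ge1$ and $\varepsilon>0$. Such bounds can be multiplied, by H\"older's inequality, and they are preserved by maxima over polynomially many indices. Let $\bm C_n=n^{-1}\sum_i\x_i\x_i^\top$. For $n\ge p$ and any numbers $g_i$,
\begin{equation}\label{eq:basic}
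\|\x_i\|_r\lesssim\sqrt p,\qquad\|\bm C_n\|_r\lesssim1,\qquad
\Big\|n^{-1}\sum_ig_i\x_i\Big\|^2\le\|\bm C_n\|\;n^{-1}\sum_ig_i^2 .
\end{equation}
The middle bound is the standard consequence of (A.1), Bernstein's inequality and a net of the sphere [cf. Section 4.6 of Vershynin (2018)].

\subsection{Preliminary Lemmas}
The weights are non-random in Lemmas \ref{lem:size}--\ref{lem:mean}. Say that a random vector $\V$ \emph{has size} $t$ if $\V$ does not depend on $Z_i$ whenever $w_i=0$, and
\[
\|\nabla_S\V\|_r\lesssim t\,n^{-|S|/2}\qquad\text{for all $r$ and all $S$, including $S=\emptyset$.}
\]

\begin{lemma}\label{lem:size}
Assume (A.1), (A.2), $n\ge p$ and $0\le w_i\le\bar w$.
\begin{enumerate}[label=(\alph*)]
\item If $\V$ has size $t$, then $\|\x_i^\top\nabla_S\V^{S'}\|_r\lesssim t\,n^{-|S\setminus\{i\}|/2}$ for disjoint $S,S'$.
\item $\G_0$ has size $\bar w\sqrt\kappa$. If $j\ge1$ and $\V_s$ has size $t_s$, then $\G_j(\V_1,\dots,\V_j)$ has size $\bar w\,t_1\cdots t_j$.
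\item If $\bar w\lesssim1$, then every $\U_a$ has size $1$.
\item If $\w$ is admissible, then $\bm R^S\prec\sqrt\kappa$, and $\U_a$ has size $n^\varepsilon\kappa^{a/2}$ for every $\varepsilon>0$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:size}.}
(a) Let $\bm W=\nabla_S\V^{S'}$. By (\ref{eq:leib}), $\|\bm W\|_r\lesssim tn^{-|S|/2}$. If $i\in S$, the claim follows from $\|\x_i\|_{2r}\lesssim\sqrt n$. If $i\notin S$, write $\bm W=\bm W^i+\nabla_i\bm W$. The first vector is independent of $\x_i$, so (A.1) gives $\|\x_i^\top\bm W^i\|_r\lesssim\|\bm W^i\|_r\lesssim tn^{-|S|/2}$. The second has norm $\lesssim tn^{-(|S|+1)/2}$ in $L^{2r}$, which compensates for $\|\x_i\|$.

(b) The Marcinkiewicz--Zygmund inequality, applied to each coordinate, gives $\|\G_0\|_r\lesssim\bar w\sqrt\kappa$. Also $\nabla_i\G_0=w_ic_{i0}\x_i/n$, and the higher differences vanish. For $j\ge1$ let $g_i=c_{ij}\prod_s\x_i^\top\V_s$ and $t=\prod_st_s$. By (a), (\ref{eq:leib}) and H\"older's inequality, $\|\nabla_Sg_i\|_r\lesssim tn^{-|S\setminus\{i\}|/2}$. Moreover
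\begin{equation}\label{eq:split}
\nabla_S\G_j(\V_1,\dots,\V_j)=n^{-1}\sum_{i\notin S}w_i(\nabla_Sg_i)\x_i+n^{-1}\sum_{i\in S}w_i(\nabla_{S\setminus\{i\}}g_i)\x_i .
\end{equation}
By (\ref{eq:basic}), the first sum is $\lesssim\bar wtn^{-|S|/2}$ in $L^r$ and the second is $\lesssim\bar w\sqrt\kappa\,tn^{-|S|/2}$.

(c) Write $\bm R\U_{a-1}=\U_{a-1}+\G_1(\U_{a-1})$ and use (b) inductively.

(d) Since $\sum_iw_i=n$, we have $\bm R=\sum_i(\bm A_i-\E\bm A_i)$ with $\bm A_i=w_ic_{i1}\x_i\x_i^\top/n$. Symmetrization and the matrix Khintchine inequality [cf. Rudelson (1999)] give, for $r\ge2$,
\[
\|\bm R\|_r\lesssim\sqrt{\log(2p)}\;\Big\|\sum_i\bm A_i^2\Big\|_{r/2}^{1/2}.
\]
Here $\|\sum_i\bm A_i^2\|\le n^{-1}\|\bm C_n\|\max_iw_i^2c_{i1}^2\|\x_i\|^2\prec\kappa$. As $\bm R-\bm R^S\prec\kappa$, the first claim follows. Next, $\nabla_S(\bm R\V)$ equals $\bm R^S\nabla_S\V$ plus the second sum in (\ref{eq:split}) with $j=1$. So multiplication by $\bm R$ multiplies the size by at most $n^\varepsilon\sqrt\kappa$. Induction in (\ref{eq:rec}) completes the proof. \qed

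\begin{lemma}\label{lem:root}
Assume (A.1), (A.2) and (A.4). With probability tending to one, uniformly over admissible $\w$, the minimizer $\hb(\w)$ exists, is unique, and satisfies $\|\hb(\w)-\bb-\bt_A\|\le n^{-2}$. On the same event, for all $S$ with $|S|\le1$,
\[
\|\bm\Psi^S(\bt_A^S)\|\le n^{-5/2},\qquad\|\bm H^S(\bt_A^S)-\bm I_p\|\le1/2 .
\]
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:root}.}
Fix a small $\varepsilon>0$. By Lemma \ref{lem:size} and Markov's inequality, with probability tending to one,
\begin{equation}\label{eq:event}
\begin{gathered}
|\x_i^\top\U_a^S|+\|\U_a^S\|\le n^\varepsilon\kappa^{a/2},\qquad\|\bm R^S\|\le n^\varepsilon\sqrt\kappa,\\
M_j(Z_i)+\|\bm C_n\|+p^{-1/2}\|\x_i\|\le n^\varepsilon
\end{gathered}
\end{equation}
for all $i\le n$, $a\le A$, $j\le A+2$ and $|S|\le1$. The rest is deterministic and is the same for each $S$, so take $S=\emptyset$. Below, $C$ depends only on $A$. By Taylor's formula and (\ref{eq:basic}),
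\[
\Big\|\bm\Psi(\bt_A)-\Big\{\G_0-\bt_A+\bm R\bt_A+\sum_{j=2}^A\G_j(\bt_A,\dots,\bt_A)\Big\}\Big\|\le n^{C\varepsilon}\kappa^{(A+1)/2}.
\]
By (\ref{eq:rec}), the expression in braces reduces to $\bm R\U_A$ and finitely many terms $\G_j(\U_{a_1},\dots,\U_{a_j})$ with $\sum_sa_s>A$. These obey the same bound. Since $\kappa^{(A+1)/2}\le n^{-3}$, we get $\|\bm\Psi(\bt_A)\|\le n^{-5/2}$. On the ball $\|\bt-\bt_A\|\le n^{-2}$,
\[
\|\bm H(\bt)-\bm I_p\|\le\|\bm R\|+\|\bm C_n\|\max_iw_iM_3(Z_i)|\x_i^\top\bt|\le n^{C\varepsilon}\sqrt\kappa\le1/2 .
\]
The objective is therefore strictly convex on this ball, and larger on its boundary than at its centre. Being convex everywhere, it has a unique minimizer, which lies in the ball. \qed

\begin{lemma}\label{lem:var}
Assume (A.1), (A.2) and $n\ge p$, and let $\w$ be admissible. For a non-random unit vector $\bm u$ and every $\varepsilon>0$, we have $\Var(\bm u^\top\U_a)\lesssim n^{\varepsilon-1}\kappa^{a-1}$.
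\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:var}.}
The Efron--Stein inequality bounds the variance by $\sum_i\E(\bm u^\top\nabla_i\U_a)^2$. We prove by induction on $a$ that
\begin{equation}\label{eq:iso}
\bm u^\top\nabla_i\U_a\prec\kappa^{(a-1)/2}/n
\end{equation}
for every random $\bm u\prec1$ which is a function of $(Z_l)_{l\ne i}$. For such $\bm u$ we have $\bm u^\top\x_i\prec1$, which settles $a=1$. For the first term of (\ref{eq:rec}),
\[
\bm u^\top\nabla_i(\bm R\U_{a-1})=(\bm R^i\bm u)^\top\nabla_i\U_{a-1}+n^{-1}w_ic_{i1}(\bm u^\top\x_i)(\x_i^\top\U_{a-1}).
\]
Both parts have the required order, by Lemma \ref{lem:size} and the induction hypothesis applied to $\kappa^{-1/2}\bm R^i\bm u$.

Now take $\bm u^\top\nabla_i\G_j(\U_{a_1},\dots,\U_{a_j})$ with $j\ge2$. Observation $i$ itself contributes a term $\prec\kappa^{a/2}/n$. For the observations $l\ne i$, write $\x_l^\top\U_{a_s}=\x_l^\top\U_{a_s}^i+\x_l^\top\nabla_i\U_{a_s}$ and expand the product. By Lemma \ref{lem:size}, the two parts are $\prec\kappa^{a_s/2}$ and $\prec\kappa^{a_s/2}n^{-1/2}$. The terms with no difference cancel. Those with at least two differences contribute $\prec\kappa^{a/2}/n$, by (\ref{eq:basic}). Those with a single difference, in position $s$, add up to $(\bm M\bm u)^\top\nabla_i\U_{a_s}$, where
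\[
\bm M=n^{-1}\sum_{l\ne i}w_lc_{lj}\x_l\x_l^\top\prod_{s'\ne s}\x_l^\top\U^i_{a_{s'}}\prec\kappa^{(a-a_s)/2}.
\]
The matrix $\bm M$ does not depend on $Z_i$, and $a_s<a$. So the induction hypothesis gives (\ref{eq:iso}). \qed

\begin{lemma}\label{lem:mean}
Assume (A.1) and (A.2). There are a finite set $\Lambda$ of nonempty multisets, depending only on $A$, and vectors $\bm\gamma_\lambda\in\mathbb R^p$, depending only on $A$, the loss and the law of $Z_1$, such that $\|\bm\gamma_\lambda\|\lesssim1$ and
\begin{equation}\label{eq:mean}
\E\bt_A=\sum_{\lambda\in\Lambda}\kappa^{|\lambda|}m_\lambda(\w)\,\bm\gamma_\lambda\qquad\text{whenever }\sum_iw_i=n .
\end{equation}
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:mean}.}
Keep $p$ and the law of $Z_1$ fixed, and let the sample size vary. Put $t_i=w_i/n$ and $L=2A$. By induction in (\ref{eq:rec}), $\U_a$ has degree at most $2a-1$ in the $t_i$, and
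\[
\bt_A=\sum_{l=1}^{L}\ \sum_{i_1,\dots,i_l}t_{i_1}\cdots t_{i_l}\,\bm K_l(Z_{i_1},\dots,Z_{i_l})
\]
with kernels $\bm K_l$ that depend neither on $n$ nor on $\w$. The expectation of a kernel depends only on which indices coincide. By inclusion and exclusion, the sum of $t_{i_1}\cdots t_{i_l}$ over a given pattern of coincidences is a universal polynomial in the power sums $\pi_r=\sum_it_i^r$, $r\le L$. Now $\pi_1=1$ and $\pi_r=n^{1-r}m_r(\w)$. Writing the coefficient of $\prod_s\pi_{\lambda_s}$ as $p^{|\lambda|}\bm\gamma_\lambda$, we obtain (\ref{eq:mean}), possibly with a constant term. The same $\bm\gamma_\lambda$ serve for all sample sizes. With unit weights and $n\to\infty$, Lemma \ref{lem:size}(d) gives $\E\bt_A\to\bm0$. So the constant term is zero.

Next take the sample size $Lp$ and a point $\bm u$ of the probability simplex in $\mathbb R^L$. Divide the sample into $L$ blocks of size $p$, and give weight $Lu_l$ to the members of block $l$. The weights are at most $L$, so Lemma \ref{lem:size}(c) and (\ref{eq:mean}) give
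\begin{equation}\label{eq:simplex}
\sup_{\bm u}\Big\|\sum_{\lambda\in\Lambda}\bm\gamma_\lambda\prod_s\pi_{\lambda_s}(\bm u)\Big\|\lesssim1,\qquad\pi_r(\bm u)=\sum_{l=1}^Lu_l^r .
\end{equation}
The Jacobian of $(\pi_1,\dots,\pi_L)$ is a nonzero multiple of a Vandermonde determinant. Hence $(\pi_2,\dots,\pi_L)$ maps the simplex onto a set with nonempty interior, and the products in (\ref{eq:simplex}) are linearly independent functions of $\bm u$. They form a fixed finite family, so each $\bm\gamma_\lambda$ is a fixed linear combination of finitely many values of the sum in (\ref{eq:simplex}). Thus $\|\bm\gamma_\lambda\|\lesssim1$. \qed

\medskip
We now define $\bm b_{\lambda,n}=\bm D_n\bm\gamma_\lambda$ in (\ref{eq:shift}). By Lemmas \ref{lem:root}--\ref{lem:mean}, and since $\E\U_1=\bm0$,
\begin{align}
\sqrt n\bm D_n(\hb(\w)-\bb)&=n^{-1/2}\sum_iw_i\bm\xi_i+\bm b_n(m(\w))+\sqrt n\sum_{a=2}^A\bm D_n(\U_a-\E\U_a)+o_p(1)\nonumber\\
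&=n^{-1/2}\sum_iw_i\bm\xi_i+\bm b_n(m(\w))+o_p(1),\label{eq:main}
\end{align}
uniformly over admissible $\w$. The last step uses $n^\varepsilon\kappa\to0$ for $\varepsilon<\delta$.

To follow the bootstrap chain, let $\mathrm S(r,l)$ be the Stirling numbers of the second kind and define
\begin{equation}\label{eq:mu}
\mu_1(0)=1,\qquad\mu_r(0)=0\ \ (r\ge2),\qquad\mu_r(j+1)=\sum_{l=1}^r\mathrm S(r,l)\mu_l(j).
\end{equation}
Then $\mu_r(1)=1$ for all $r$. Put $\bm h(j)=\bm b_n(\mu(j))$, so that $\bm h(0)=\bm0$, and write $\partial\bm h(j)=\bm h(j+1)-\bm h(j)$. Let $\nu_r=r!/2^{r-1}$.

\begin{lemma}\label{lem:chain}
Assume (A.1)--(A.4). For fixed $j,k\ge0$,
\begin{gather}
\sup_{B\in\mathcal C_q}\big|\Pb(\bm T^{(j)}\in B\mid\mathcal F_j)-\Phi(B-\partial\bm h(j);\bm\Sigma_n)\big|=o_p(1),\label{eq:cond}\\
\partial^{k+1}\bm h(0)=\sqrt n\,\kappa^{k+1}\Big\{(k+1)!\sum_{|\lambda|=k+1}\nu_\lambda\bm b_{\lambda,n}+O(\kappa)\Big\}.\label{eq:diff}
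\end{gather}
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:chain}.}
By the Chernoff bound for binomial variables, $\max_iw_i^{(j+1)}\le2\max_iw_i^{(j)}+3\log n$ with probability at least $1-n^{-2}$. So each $\w^{(j)}$ is admissible with probability tending to one. Given an admissible $\w^{(j)}$, the formula for binomial moments shows that $m_r(\w^{(j+1)})$ has mean $\sum_l\mathrm S(r,l)m_l(\w^{(j)})+O(n^{\varepsilon-1})$. Changing one of the $n$ draws changes $m_r(\w^{(j+1)})$ by an amount $\prec1/n$. So its conditional variance is $O(n^{\varepsilon-1})$, by the Efron--Stein inequality. By induction, $m_r(\w^{(j)})=\mu_r(j)+O_p(n^{\varepsilon-1/2})$ for $j\ge1$. Therefore
\[
\bm b_n(m(\w^{(j)}))=\bm h(j)+O_p(n^\varepsilon\kappa)=\bm h(j)+o_p(1).
\]
The weights are independent of the data, so (\ref{eq:main}) can be applied conditionally on them. It gives
\[
\bm T^{(j)}=\bm L_j+\partial\bm h(j)+o_p(1),\qquad\bm L_j=n^{-1/2}\sum_i\big(w_i^{(j+1)}-w_i^{(j)}\big)\bm\xi_i,
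\]
where $\w^{(0)}=\bm0$. By Markov's inequality, the remainder is also negligible conditionally on $\mathcal F_j$, in probability.

For $j\ge1$ and given $\mathcal F_j$, the vector $\bm L_j$ is a centred and normalized sum of $n$ iid draws from the law with mass $w_i^{(j)}/n$ at $\bm\xi_i$. This law has covariance $\bm\Sigma_n+o_p(1)$ and third absolute moment $O_p(1)$. The vector $\bm L_0$ is a normalized iid sum with covariance $\bm\Sigma_n$ and bounded third moments. Lyapunov's theorem applies in both cases. Weak convergence to a nondegenerate normal law is uniform over $\mathcal C_q$ [cf. Bhattacharya and Rao (1986)]. Arguing along subsequences, we conclude that the conditional law of $\bm T^{(j)}-\partial\bm h(j)$ is within $o_p(1)$ of $\Phi(\cdot\,;\bm\Sigma_n)$ on $\mathcal C_q$. Since $\mathcal C_q$ is invariant under translations, (\ref{eq:cond}) follows, however large the shift is.

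By (\ref{eq:mu}), $\partial\mu_r$ equals $\binom r2\mu_{r-1}$ plus a combination of lower moments. By induction, $\mu_r(j)$ is a polynomial in $j\ge0$ of degree $r-1$ with leading coefficient $\nu_r$, because $(r-1)\nu_r=\binom r2\nu_{r-1}$. So $\mu_\lambda(j)$ has degree $|\lambda|$ and leading coefficient $\nu_\lambda$. Its difference of order $k+1$ is zero if $|\lambda|\le k$, and is $(k+1)!\,\nu_\lambda$ if $|\lambda|=k+1$. This proves (\ref{eq:diff}). \qed

\medskip
The last lemma identifies the coefficients in the examples. Both have the form $\x=(v,\chi\bm z)$ and $\bb=(\tau,\bm0)$, with $v=1$, $\tau=0$ in LS and $\chi=1$ in LR. We return to these original coordinates. The bounds above are unaffected, because $\bm J=\mathrm{diag}(J_1,J_2\bm I_{p-1})$ with positive constants $J_1,J_2$.

Let $\varphi(t)=-\ell'(y,\tau v+t)$. Let $w\ge0$ be a bounded random variable with moments $m_r$, where $m_1=1$, and let $N\sim N(0,1)$. Take $w$, $N$ and $(v,\chi,y)$ independent. For $g\ge0$ let $f$ be the unique solution of $f=t+w\chi g\,\varphi(f)$, and put $Y(t)=\varphi(f)$. Then $Y'(t)=\varphi'(f)/(1-w\chi g\varphi'(f))$. With $Y$ and $Y'$ evaluated at $t=\vartheta v+\chi\sqrt sN$, consider the equations
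\begin{equation}\label{eq:se}
\E[wvY]=0,\qquad-g\,\E[w\chi Y']=\kappa,\qquad s\,\E[w\chi Y']+g\,\E[w^2\chi Y^2]=0 .
\end{equation}
They are weighted forms of the equations of El Karoui et al. (2013) and Sur and Cand\`es (2019).

In both examples the derivatives of $Y$ in $(t,g)$ grow at most linearly in $t$. Since the odd moments of $N$ vanish, the left sides of (\ref{eq:se}) have Taylor expansions of all orders in $(\vartheta,s,g)$ at the origin. They vanish there, and their linear parts have the forms $-J_1\vartheta+c_1s+c_2g$, $J_2g$ and $-J_2s+c_3g$. This linear map is invertible, so (\ref{eq:se}) has a unique formal solution in powers of $\kappa$ without constant term. As $Y$ depends on $(w,g)$ only through $wg$, the formal system is unchanged by $(m_r,g,\kappa)\mapsto(c^{r-1}m_r,g/c,\kappa/c)$. Hence the solution has the form
\[
\vartheta=\sum_{d\ge1}\vartheta_d(m)\kappa^d,\qquad\vartheta_d(m)=\sum_{|\lambda|=d}b_\lambda m_\lambda .
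\]

\begin{lemma}\label{lem:se}
Fix $d\ge1$. If $A$ is large enough, then in both examples $b_{\lambda,n}\to b_\lambda$ as $p\to\infty$ for all $|\lambda|\le d$. (We put $b_{\lambda,n}=0$ for $\lambda\notin\Lambda$.)
\end{lemma}

\noindent\textbf{Proof of Lemma \ref{lem:se}.}
By Lemma \ref{lem:mean}, $b_{\lambda,n}$ depends on $n$ only through $p$. We may therefore choose the sample size. Let $n$ be the least multiple of $L=2A$ above $p^{1+\delta'}$, where $\delta'=1/(20d+20)$. Then $n^{-1/20}\lesssim\kappa^{d+1}$. Take $A>d$ so large that Lemma \ref{lem:root} applies to this $n$. Fix $\bm u$ in the simplex, use the weights $Lu_l$ on $L$ equal blocks, and let $w$ have their empirical law.

Write $\bt=\bt_A=(\vartheta,\bm\eta)$, $f_i=\x_i^\top\bt$, $\bm H=\bm H(\bt)$, $\bm H^i=\bm H^i(\bt^i)$, $s=\|\bm\eta\|^2$ and $g=n^{-1}\operatorname{tr}\bm H^{-1}$. The $O(\cdot)$ bounds below hold simultaneously in $i$ with probability tending to one. By Lemma \ref{lem:root}, the inverses of $\bm H$ and $\bm H^i$ are bounded.

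\emph{Step 1: the fitted values.} By Lemma \ref{lem:size}, $\nabla_i\bt\prec n^{-1/2}$ and $\x_l^\top\nabla_i\bt\prec n^{-1/2}$ for $l\ne i$. Expanding $\bm\Psi(\bt)-\bm\Psi^i(\bt^i)=O(n^{-5/2})$ about $\bt^i$ and using (\ref{eq:basic}) gives the first of the relations
\[
\bm H^i\nabla_i\bt=n^{-1}w_i\varphi_i(f_i)\x_i+O(n^{\varepsilon-1}),\qquad
\bm H=\bm H^i-n^{-1}w_i\varphi_i'(f_i)\x_i\x_i^\top+O(n^{\varepsilon-1/2}).
\]
The second holds in operator norm because $\varphi_l'$ is Lipschitz. It implies $n^{-1}\operatorname{tr}(\bm H^i)^{-1}=g+O(n^{\varepsilon-1/2})$. Since $\bm H^i$ is independent of $Z_i$, concentration of Gaussian quadratic forms yields $n^{-1}\x_i^\top(\bm H^i)^{-1}\x_i=\chi_ig+O(n^{\varepsilon-1/2})$. Put $N_i=\bm z_i^\top\bm\eta^i$. The first relation and the Sherman--Morrison formula now give
\begin{align*}
f_i&=\vartheta v_i+\chi_iN_i+w_i\chi_ig\,\varphi_i(f_i)+O(n^{-1/3}),\\
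n^{-1}\x_i^\top\bm H^{-1}\x_i&=\chi_ig/\{1-w_i\chi_ig\,\varphi_i'(f_i)\}+O(n^{-1/3}).
\end{align*}
Let $Y_i,Y_i'$ be $Y,Y'$ for observation $i$, evaluated at $\vartheta v_i+\chi_iN_i$. The map $f\mapsto f-w_i\chi_ig\varphi_i(f)$ has slope at least one, so $f_i$ is within $O(n^{-1/3})$ of the root that defines $Y_i$. We insert this into three facts: the first coordinate of $\bm\Psi(\bt)$ is $O(n^{-5/2})$; $\operatorname{tr}(\bm H^{-1}\bm H)=p$; and $(0,\bm\eta)^\top\bm\Psi(\bt)=O(n^{-5/2})$. Up to errors $O(n^{-1/4})$, they become
\begin{equation}\label{eq:emp}
\frac1n\sum_iw_iv_iY_i=0,\qquad-\frac gn\sum_iw_i\chi_iY_i'=\kappa,\qquad\frac1n\sum_iw_i\chi_iY_i(N_i+w_igY_i)=0 .
\end{equation}

\emph{Step 2: averaging.} First replace $(\vartheta,g)$ by a non-random point of $[-1,1]\times[0,1]$. Let $\zeta_i$ be the $i$th summand of one of the sums, minus its expectation over $Z_i$. For $l\ne i$, the variable $\zeta_i^l$ does not depend on $Z_l$, so $\E\zeta_i^l\zeta_l=0$. Also $\nabla_l\zeta_i\prec n^{-1/2}$, because $\nabla_l\bm\eta^i\prec n^{-1/2}$ is independent of $\bm z_i$. Therefore $\E(n^{-1}\sum_i\zeta_i)^2\lesssim n^{\varepsilon-1/2}$.

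The averages are Lipschitz in $(\vartheta,g)$ with constants $\prec1$. Chebyshev's inequality on a grid of mesh $n^{-1/16}$ then gives $n^{-1}\sum_i\zeta_i=O(n^{-1/20})$ uniformly in $(\vartheta,g)$. Given the other observations, $N_i$ is centred normal, independent of $(v_i,\chi_i,y_i)$, with standard deviation $\|\bm\eta^i\|=\sqrt s+O(n^{-1/3})$. So (\ref{eq:emp}), with Gaussian integration by parts in the third equation, shows that the random point $(\vartheta,s,g)$ satisfies (\ref{eq:se}) up to $O(n^{-1/20})=O(\kappa^{d+1})$.

\emph{Step 3: comparing coefficients.} The point $(\vartheta,s,g)$ tends to zero and the linear part of (\ref{eq:se}) is invertible, so the point is $O(\kappa)$. Replace the left sides of (\ref{eq:se}) by their Taylor polynomials of degree $d$ and apply the inverse function theorem. This gives $\vartheta=\sum_{l\le d}\vartheta_l(m)\kappa^l+O(\kappa^{d+1})$. By Lemmas \ref{lem:var} and \ref{lem:mean}, we also have $\vartheta=\sum_{|\lambda|\le d}\kappa^{|\lambda|}m_\lambda b_{\lambda,n}+O(\kappa^{d+1})$. Hence, for each fixed $\bm u$,
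\[
\sum_{|\lambda|\le d}\kappa^{|\lambda|}(b_{\lambda,n}-b_\lambda)\,L^{|\lambda|}\prod_l\pi_{\lambda_l}(\bm u)=O(\kappa^{d+1}).
\]
This is a non-random statement. The products are linearly independent functions of $\bm u$, as in Lemma \ref{lem:mean}. Using finitely many $\bm u$, we get $b_{\lambda,n}-b_\lambda=O(\kappa)\to0$. \qed

\subsection{Proof of Results}
\noindent\textbf{Proof of Theorem \ref{th:exp}.}
The expansion is (\ref{eq:main}), and the vectors $\bm b_{\lambda,n}=\bm D_n\bm\gamma_\lambda$ are bounded by Lemma \ref{lem:mean}. Relation (\ref{eq:normal}) follows from (\ref{eq:cond}) with $j=0$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th:boot}.}
For Efron's bootstrap, use (\ref{eq:cond}) with $j=0,1$ and translate all sets by $\partial\bm h(0)$. This gives $\Delta_n^*=d_n(\bm e_{1,n})+o_p(1)$ with $\bm e_{1,n}=\partial^2\bm h(0)$, which is $O(\sqrt n\kappa^2)$ by (\ref{eq:diff}).

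For the perturbation bootstrap, put $m_r^G=\E G_1^r$. By (A.5), $\w$ is admissible with probability tending to one, and $m_r(\w)=m_r^G+O_p(n^{-1/2})$. Let $\bar{\bm\xi}$ be the average of the $\bm\xi_i$. Theorem \ref{th:exp} gives
\[
\bm T_n^*=\bar G_n^{-1}n^{-1/2}\sum_i(G_i-1)(\bm\xi_i-\bar{\bm\xi})+\bm b_n(m^G)-\bm h(1)+o_p(1).
\]
Given the data, the first term is asymptotically $N(\bm0,\bm\Sigma_n)$ by Lyapunov's theorem. Translating as before, we obtain the claim with
\begin{equation}\label{eq:pert}
\bm e_{1,n}=\bm b_n(m^G)-2\bm h(1)=\sqrt n\sum_{\lambda\in\Lambda}\kappa^{|\lambda|}(m_\lambda^G-2)\,\bm b_{\lambda,n}.
\end{equation}
The term with $|\lambda|=1$ vanishes, because $m_2^G=2$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th:res}.}
Normalize so that $\E\x\x^\top=\bm I_p$. Let $\mathcal G$ be the class of laws $G$ with $\int\psi\,dG=0$ and $\gamma_G:=\int\psi'dG\ge\gamma_F/2$. When the errors have law $G$, divide the loss by $\gamma_G$. Then $\bm J=\bm I_p$ and $c_{ij}=(-1)^j\psi^{(j)}(\epsilon_i)/(j!\gamma_G)$. Lemmas \ref{lem:size}--\ref{lem:mean} hold with unit weights, uniformly over $\mathcal G$. Put $\bm\gamma(G)=\E_G\bt_A$, where the expectation includes the design $\bm X=(\x_i)_{i\le n}$. By Lemma \ref{lem:mean}, $\sup_{\mathcal G}\|\bm\gamma(G)\|\lesssim\kappa$.

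\emph{Step 1: uniformity given the design.} The law $\hat F$ depends on $\bm X$, so we need bounds that hold for all $G$ at once. Let $\mathcal V$ be the space of functions on $\mathcal G$ which are polynomials, of a fixed degree, in $1/\gamma_G$ and in the mixed moments of $(\psi,\dots,\psi^{(A)})$ under $G$ up to a fixed order. It is a finite-dimensional space of bounded functions and does not depend on $n$. So there are $G_1,\dots,G_{l_0}\in\mathcal G$ with
\[
\sup_{\mathcal G}|f|\lesssim\sum_{l\le l_0}|f(G_l)|\qquad\text{for all }f\in\mathcal V.
\]
Let $Q\ge0$ be one of $(\x_i^\top\U_a)^{2r}$, $\|\U_a\|^{2r}$, $\operatorname{tr}\bm R^{2r}$ and $\|\bm D_n(\U_a-\E_G\U_a)\|^2$. Each is a polynomial of bounded degree in the $c_{ij}$. For suitable $\mathcal V$, the function $G\mapsto\E_G[Q\mid\bm X]$ therefore lies in $\mathcal V$ for every $\bm X$. Hence
\[
\E\sup_{G\in\mathcal G}\E_G[Q\mid\bm X]\lesssim\sup_{G\in\mathcal G}\E_GQ .
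\]
The factor $p$ in $\operatorname{tr}\bm R^{2r}\le p\|\bm R\|^{2r}$ is harmless, since $r$ is arbitrary. Thus, for a set of designs with probability tending to one, two things hold uniformly in $G$. The event (\ref{eq:event}) with $S=\emptyset$ has conditional probability tending to one, and the sum over $a\ge2$ in (\ref{eq:main}) is conditionally negligible. By regression equivariance, on the event $\hat F\in\mathcal G$ we get
\begin{equation}\label{eq:res}
\bm T_n^*=\gamma_{\hat F}^{-1}n^{-1/2}\sum_i\psi(\epsilon_i^*)\bm D_n\x_i+\sqrt n\bm D_n\bm\gamma(\hat F)+o_p(1).
\end{equation}

\emph{Step 2: the residual law.} Let $\hat\bt=\hb_n-\bb$ and $t_n=\kappa+n^{-1/2}$. Lemmas \ref{lem:size}--\ref{lem:mean} give $\|\hat\bt\|=O_p(\sqrt\kappa)$ and $(\E\x)^\top\hat\bt=O_p(t_n)$. Let $f$ be bounded with two bounded derivatives. Then $n^{-1}\sum_if'(\epsilon_i)\x_i$ is within $O_p(\sqrt\kappa)$ of $\E f'(\epsilon)\,\E\x$. So Taylor's formula gives
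\[
n^{-1}\sum_if(\hat\epsilon_i)=\int f\,dF+O_p(t_n).
\]
Taking $f=\psi$ and $f=\psi'$ shows that $\hat t=O_p(t_n)$. Hence $\int f\,d(\hat F-F)=O_p(t_n)$ for each such $f$, and $\Pb(\hat F\in\mathcal G)\to1$.

\emph{Step 3: the shifts.} For a unit vector $\bm u$, the function $\bm u^\top\bm\gamma(\cdot)$ lies in $\mathcal V$ and has supremum $\lesssim\kappa$. So its coefficients in a fixed basis of $\mathcal V$ consisting of monomials are $\lesssim\kappa$, uniformly in $\bm u$. By Step 2,
\[
\sqrt n\,\|\bm\gamma(\hat F)-\bm\gamma(F)\|=O_p(\sqrt n\kappa t_n)=O_p(p^2n^{-3/2}+\kappa)=o_p(1).
\]
Given the data, the first term of (\ref{eq:res}) is centred, has covariance $\bm\Sigma_n+o_p(1)$, and satisfies Lyapunov's condition in probability. Thus $\bm T_n$ and $\bm T_n^*$ are both asymptotically $N(\bm0,\bm\Sigma_n)$ after subtraction of the same vector $\sqrt n\bm D_n\bm\gamma(F)$. Translation invariance of $\mathcal C_q$ finishes the proof. \qed

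\medskip
\noindent\textbf{Proof of Theorem \ref{th:iter}.}
Let $z=\Phi^{-1}(\alpha)$. We claim that for fixed $k\ge1$ and $j\ge0$,
\begin{equation}\label{eq:tk}
t_{k,j}=\sigma_nz+\partial h(j)+(-1)^{k+1}\partial^{k+1}h(j)+o_p(1).
\end{equation}
By (\ref{eq:cond}), $t_{1,j}=\sigma_nz+\partial h(j+1)+o_p(1)$, which is the case $k=1$. If the claim holds for $k-1\ge1$, then
\[
T^{(j+1)}-t_{k-1,j+1}=\{T^{(j+1)}-\partial h(j+1)-\sigma_nz\}+(-1)^{k+1}\partial^kh(j+1)+o_p(1).
\]
Given $\mathcal F_{j+1}$, the term in braces is asymptotically normal with $\alpha$-quantile zero. So the quantile in (\ref{eq:iter}) is $(-1)^{k+1}\partial^kh(j+1)+o_p(1)$. Adding $t_{k-1,j}$ gives (\ref{eq:tk}). The theorem follows from (\ref{eq:tk}) and (\ref{eq:cond}) with $j=0$, taking $e_{k,n}=\partial^{k+1}h(0)$ and using (\ref{eq:diff}). \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{th:sharp}.}
Sufficiency has been proved. Include the normal approximation as the case $k=0$. If $p\ne o(n^{(2k+1)/(2k+2)})$, pass to a subsequence on which $\sqrt n\kappa^{k+1}$ is bounded away from zero. Then $p\to\infty$. Take $A$ large enough for Lemma \ref{lem:se} with $d=k+1$. By (\ref{eq:diff}),
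\[
\partial^{k+1}h(0)=\sqrt n\kappa^{k+1}\{(k+1)!\,\vartheta_{k+1}(\nu)+o(1)\}.
\]
Likewise (\ref{eq:pert}) equals $\sqrt n\kappa^2\{\vartheta_2(m^G)-2\vartheta_2(1,1,\dots)+o(1)\}$. In view of (\ref{eq:normal}) and Theorems \ref{th:boot} and \ref{th:iter}, all the assertions follow once these limiting constants are shown to be nonzero.

\emph{Parts 1 and 2.} Here $Y=(y-t)/(1+w\chi g)$. Put
\[
M=\E\frac w{1+wg}-1=-m_2g+m_3g^2-\cdots.
\]
The first two equations of (\ref{eq:se}) read
\[
\vartheta=\frac{\omega(1-\omega)M}{1+\omega M},\qquad g(1+M)=t,\quad\text{where now }t=\kappa/\omega .
\]
The second gives $M=-m_2t+(m_3-m_2^2)t^2+\cdots$. The coefficients are integer polynomials in the $m_r$ and do not involve $\omega$. Writing $[t^d]$ for the coefficient of $t^d$, we get
\[
\vartheta_d(m)=(1-\omega)\,\omega^{1-d}\sum_{j=1}^d(-\omega)^{j-1}[t^d]M^j .
\]
At $m=\nu$ the sum is a polynomial in $\omega$ with rational coefficients and leading coefficient $-\nu_2^d=-1$. It cannot vanish at the transcendental number $1/e$. This proves part 1.

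For $d=2$ the sum is $m_3-(1+\omega)m_2^2$. Hence
\[
\vartheta_2(m^G)-2\vartheta_2(1,1,\dots)=\frac{1-\omega}{\omega}\,\big(\E G_1^3-4-2\omega\big),
\]
which proves part 2.

\emph{Part 3.} Each $\vartheta_d(m)$ is a polynomial in $1/J_1$, $1/J_2$ and finitely many expectations $\E[v^iP(\tau v)]$, where $P$ is a polynomial in the logistic function. So it is smooth in $\tau\in\mathbb R$. Substituting $t=\tau v$ shows that it is real analytic on $(0,\infty)$. It is therefore enough to show that $\vartheta_1(\nu)$ and $\vartheta_2(\nu)$ are nonzero for all small $\tau>0$.

Replace $(v,N)$ by $(yv,yN)$. We may then take $y=1$, with $\E v=\tau/2+O(\tau^3)$ and $\E v^2=1$. After absorbing $\tau v$ into $f$, we have
\[
Y=\frac1{1+e^f},\qquad f=(\tau+\vartheta)v+\sqrt sN+wgY .
\]
The following statements are about the coefficients of formal series in $\kappa$. At $\tau=0$ the solution has $\vartheta=0$, so $\tau+\vartheta=O(\tau)$. The first equation of (\ref{eq:se}) then gives
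\begin{equation}\label{eq:ratio}
\tau+\vartheta=\tau\,\frac{2\E[wY]}{-4\E[wY']}+O(\tau^2),
\end{equation}
where the ratio is evaluated at the solution for $\tau=0$.

For that solution put $\bar g=g/4$ and $\bar s=s/4$, both of order $\kappa$. We have $2Y=1-f/2+f^3/24-\cdots$, and so $f=(\sqrt sN+2\bar gw)/(1+\bar gw)$ up to terms of order $\kappa^{5/2}$. Also $-4Y'=W/(1+\bar gwW)$, where $W=1-f^2/4+f^4/24-\cdots$. Taking expectations,
\begin{align*}
2\E[wY]&=1-m_2\bar g+m_3\bar g^2+m_2\bar g\bar s+O(\kappa^3),\\
-4\E[wY']&=1-\bar s-m_2\bar g+4m_2\bar g\bar s+2\bar s^2+O(\kappa^3),\\
4\E[w^2Y^2]&=m_2-2m_3\bar g+m_2\bar s+O(\kappa^2).
\end{align*}
The last two equations of (\ref{eq:se}) say that the second line equals $\kappa/\bar g$ and the third equals $\bar s\kappa/\bar g^2$. Hence
\[
\bar g=\kappa+2m_2\kappa^2+O(\kappa^3),\qquad\bar s=m_2\kappa+(5m_2^2-2m_3)\kappa^2+O(\kappa^3).
\]
Up to $O(\kappa^3)$, the ratio in (\ref{eq:ratio}) is thus
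\[
\frac{1-m_2\kappa+(m_3-m_2^2)\kappa^2}{1-2m_2\kappa+(2m_3-m_2^2)\kappa^2}=1+m_2\kappa+(2m_2^2-m_3)\kappa^2+O(\kappa^3).
\]
Since $\nu_2=1$ and $\nu_3=3/2$, we obtain $\vartheta_1(\nu)=\tau+O(\tau^2)$ and $\vartheta_2(\nu)=\tau/2+O(\tau^2)$. Part 3 follows, with $\mathcal N$ the set of positive zeros of $\vartheta_1(\nu)\vartheta_2(\nu)$. \qed

\end{document}
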